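\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\St}{\mathsf P}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Homeo}{Homeo}

\begin{document}
\title{The nilpotency class in the revised Ghys conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Csik\'os, Pyber and Szab\'o proved that a finite group acting effectively on a manifold with finitely generated homology has a nilpotent normal subgroup of bounded index. They asked whether its class can be taken to be two. We prove that the class can be bounded by a polynomial in the dimension alone, for all continuous actions. We also prove that no bound independent of the dimension exists, even for free smooth actions on products of spheres. In particular, their question has a negative answer.
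\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Previous results}
Let $M$ be a topological $d$-manifold with $H_*(M;\Z)$ finitely generated. Csik\'os, Pyber and Szab\'o \cite[Theorem 1.4]{CPS} proved the revised Ghys conjecture in the following form: every finite subgroup of $\Homeo(M)$ has a nilpotent normal subgroup whose index is bounded in terms of $d$ and $H_*(M;\Z)$.

Their theorem does not bound the nilpotency class. They asked whether class two suffices for smooth actions on compact manifolds \cite[Question 1.5]{CPS}. This holds for closed $4$-manifolds, by Mundet i Riera and S\'aez-Calvo \cite{MSC}, and the analogue for birational automorphism groups is a theorem of Guld \cite{Gu}. In the other direction, D.~R.~Szab\'o \cite{Sz} showed that all finite groups of class at most two and rank at most $r$ act effectively on one compact manifold. Mundet i Riera asked whether any closed manifold admits effective actions of $p$-groups of class at least three for arbitrarily large primes $p$ (\cite{M1} and \cite[Question 7.10]{M2}).

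To my knowledge, no example needing class greater than two was known. Nor was any general upper bound on the class known, even one depending on $M$.

\subsection*{New results}
The first result strengthens the main theorem of \cite{CPS} under the same hypotheses.

\begin{mainthm}\label{A}
Let $M$ be a topological $d$-manifold with $H_*(M;\Z)$ finitely generated. Every finite group acting continuously and effectively on $M$ has a nilpotent normal subgroup of class at most $1540(d+1)^6$ whose index is bounded in terms of $d$ and $H_*(M;\Z)$.
\end{mainthm}

The second shows that the class must be allowed to grow with $d$. For an odd prime $p$, put
\[
G_{p,k}=\langle a,b\mid a^{p^k}=b^{p^{k-1}}=1,\ bab^{-1}=a^{1+p}\rangle .
\]
Its lower central series is $\gamma_{i+1}=\langle a^{p^i}\rangle$ for $i\ge1$, so it has class exactly $k$.

\begin{mainthm}\label{B}
Let $k\ge2$. For every prime $p>k^2$, the group $G_{p,k}$ acts freely and smoothly on the closed $(k^2+3)$-manifold
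\[
M_k=T^2\times S^2\times\prod_{j=2}^kS^{2j-1}.
\]
\end{mainthm}

A proper subgroup of a $p$-group has index at least $p$. So the $12$-manifold $T^2\times S^2\times S^3\times S^5$ answers the question of Csik\'os, Pyber and Szab\'o negatively, and that of Mundet i Riera positively.

Let $c(d)$ be the least bound on the class for which Theorem~\ref{A} holds in dimension $d$. Multiplying $M_k$ by tori, we obtain
\[
\lfloor\sqrt{d-3}\rfloor\le c(d)\le1540(d+1)^6\qquad(d\ge7).
\]
The exact order of growth is not determined here. The bound on the class also gives a statement about infinite groups.

\begin{maincor}\label{C}
The conclusion of Theorem~\ref{A} holds for all locally finite subgroups of $\Homeo(M)$. In particular, they are virtually nilpotent.
\end{maincor}

\subsection*{Method}
Theorem~\ref{B} is proved in Section~\ref{examples}, independently of the rest. For Theorem~\ref{A} we use \cite{CPS} to reduce to $p$-groups. The main step is Proposition~\ref{main}: when an element normalizes $(\Z/p^n)^s$, its eigenvalues are $p$-adically close to roots of unity of bounded order. The proof applies Browder's exponent argument \cite{Br} with twisted coefficients. It is a $p$-adic counterpart of the comparison of representations in \cite[Lemma 5.2]{CPS}. Point stabilizers are controlled by $p$-local lifts of Wu classes of topological bundles.

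Manifolds are Hausdorff and second countable, and may have boundary. Cohomology of general spaces is sheaf cohomology. We write $\Z_p$ for the $p$-adic integers, and $v$ for the valuation of $\overline{\Q}_p$ with $v(p)=1$.

\section{Proof of Theorem \ref{B}}\label{examples}

Fix $k\ge2$ and a prime $p>k^2$, and put $u=1+p$. Let $A\subset S^1$ be the subgroup of order $p^k$, let $\chi$ be its standard character, and let $t=c_1(\chi)\in H^2(A;\Z)$. Define
\[
V_j=\chi^{p^{k-j}}\oplus\chi^{\oplus(j-1)}\quad(1\le j\le k),
\qquad F=\prod_{j=1}^kS(V_j).
\]
Then $F=S^1\times S^3\times\dots\times S^{2k-1}$ has dimension $k^2$. The action of $A$ is free, because it is free on the last factor. Let $\pi\colon F\to L=F/A$ be the quotient map.

The action extends to $S^1$, so it is trivial on cohomology. By transfer,
\begin{equation}\label{transfer}
\pi^*\colon H^*(L;C)\xrightarrow{\ \cong\ }H^*(F;C)
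\end{equation}
for every finite abelian group $C$ of order prime to $p$.

\begin{lem}\label{phi}
There is a map $\phi\colon F\to F$, homotopic to the identity, such that $\phi(ax)=a^u\phi(x)$ for all $a\in A$ and $x\in F$.
\end{lem}

\begin{proof}
Let $S_j'$ be the sphere $S(V_j)$ with $a$ acting as $a^u$. We must show that each projection $\mathrm{pr}_j$ is homotopic to an equivariant map $F\to S'_j$. For $j=1$ the projection is already equivariant, since $up^{k-1}\equiv p^{k-1}\pmod{p^k}$. So let $j\ge2$.

Let $x_i\in H^{2i-1}(F;\Z)$ be the pullback of the generator from $S(V_i)$. In the Serre spectral sequence of $F\to L\to BA$, the class $x_i$ transgresses, up to sign, to the Euler class $p^{k-i}t^i$ of $V_i$. Thus $px_j$ transgresses to $\pm p^{k-j+1}t^j$. This class has already been killed by the differential of $tx_{j-1}$. Hence $px_j$ is a permanent cycle, that is,
\begin{equation}\label{descends}
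px_j\in\pi^*H^{2j-1}(L;\Z).
\end{equation}

Equivariant maps $F\to S_j'$ are sections of the bundle $\mathcal S=F\times_AS_j'\to L$. Let $\mathcal S_i\to L$ be its $i$-th fibrewise Postnikov stage. The coefficient systems $\pi_i(S^{2j-1})$ are trivial, because $A$ acts through a connected group. We construct, by induction on $i$ with $2j-1\le i\le k^2$, a section $\sigma_i$ of $\mathcal S_i$ whose pullback to $F$ is homotopic to the section defined by $\mathrm{pr}_j$.

Raising every coordinate to the power $u$ and normalizing gives an equivariant map $S(V_j)\to S'_j$ of degree $u^j$. So $\mathcal S_{2j-1}$ has a section whose pullback $F\to K(\Z,2j-1)$ represents $u^jx_j$. We may alter this section by any class in $H^{2j-1}(L;\Z)$. Since $p$ divides $1-u^j$, equation \eqref{descends} gives $\sigma_{2j-1}$.

Now let $2j-1<i\le k^2$. As $i<2p$, Serre's theorem says that $C=\pi_i(S^{2j-1})$ is finite of order prime to $p$. By homotopy lifting, $\pi^*\sigma_{i-1}$ has a lift $\sigma'$ to the $i$-th stage which is homotopic to the section defined by $\mathrm{pr}_j$. The obstruction in $H^{i+1}(L;C)$ to lifting $\sigma_{i-1}$ therefore pulls back to zero, and so vanishes by \eqref{transfer}. Choose a lift. Its pullback differs from $\sigma'$ by a class in $H^i(F;C)$. By \eqref{transfer} again, we can alter the lift to remove this difference. This gives $\sigma_i$.

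Since $\dim L=\dim F=k^2$, the section $\sigma_{k^2}$ lifts to a section of $\mathcal S$ whose pullback is homotopic to $\mathrm{pr}_j$.
\end{proof}

\subsection*{A free action on a complex}
Put
\[
\widetilde Y=\bigl(F\times[0,1]\times\Z/p^{k-1}\bigr)\big/\,(x,1,i)\sim(\phi(x),0,i+1).
\]
Since $u^{p^{k-1}}\equiv1\pmod{p^k}$, the formulas
\[
a(x,r,i)=(a^{u^i}x,r,i)\quad(a\in A),\qquad b(x,r,i)=(x,r,i-1)
\]
are well defined. They respect the gluing by Lemma~\ref{phi}, and they satisfy $bab^{-1}=a^u$. So $G_{p,k}$ acts on $\widetilde Y$. The action is free, because $A$ acts freely on $F$ and every element outside $A$ changes $i$.

The quotient $Y$ is the mapping torus of the homotopy equivalence $L\to L$ induced by $\phi$. It therefore has the homotopy type of a finite Poincar\'e complex of dimension $n=k^2+1$. Since $\phi\simeq\mathrm{id}$,
\[
\widetilde Y\simeq X:=S^1\times F.
\]
The covering $q\colon\widetilde Y\to Y$ has odd degree, so $Y$ is orientable.

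Let $C$ be finite of order prime to $p$. By \eqref{transfer}, the Wang sequence of $Y$ is a short exact sequence
\[
0\to H^{*-1}(L;C)\to H^*(Y;C)\to H^*(L;C)\to0.
\]
It maps to the Wang sequence of $\widetilde Y$ by $p^{k-1}\pi^*$ on the left and by $\pi^*$ on the right. Thus $q$ induces an isomorphism on $H^*(-;C)$.

Let $BSG$ be the classifying space of oriented stable spherical fibrations. The homotopy groups of the infinite loop spaces $SG$ and $BSG$ are positive stable stems. In degrees at most $n$ they are finite of order prime to $p$, because $n<2p-3$. The Atiyah--Hirzebruch spectral sequence now gives
\begin{equation}\label{SG}
[Y,BSG]\cong[\widetilde Y,BSG],\qquad [Y,SG]\cong[\widetilde Y,SG].
\end{equation}

\subsection*{Surgery}
The manifold $X$ is stably parallelizable. By \eqref{SG}, the Spivak fibration of $Y$ is trivial. Hence there is a smooth degree one normal map $f$ to $Y$ whose bundle over $Y$ is trivial.

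Normal invariants of $Y$ form a torsor under $[Y,G/O]$, compatibly with finite coverings. Compare the lift $\widetilde f$ with a degree one homotopy equivalence $h\colon X\to\widetilde Y$. Both have trivial bundle, so their difference in $[\widetilde Y,G/O]$ comes from $[\widetilde Y,SG]$. By \eqref{SG}, we can change $f$ so that $\widetilde f$ is normally bordant to $h$.

We use Wall's $\pi$--$\pi$ theorem \cite[Theorem 3.3]{Wa}, in its version for homotopy equivalences. Take a finite connected Poincar\'e pair of dimension at least $6$ whose boundary is connected and includes by a $\pi_1$-isomorphism. Then every normal bordism class contains a homotopy equivalence of pairs, and this is unique up to $h$-cobordism of pairs.

Apply the existence statement to $f\times\mathrm{id}_{D^3}$. We get a compact smooth manifold $W$ and a homotopy equivalence
\[
(W,\partial W)\to(Y\times D^3,Y\times S^2).
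\]
The group $G_{p,k}$ acts freely and smoothly on the corresponding cover $\widetilde W$. The lifted homotopy equivalence is normally bordant to $h\times\mathrm{id}_{D^3}$. By uniqueness, $\partial\widetilde W$ is $h$-cobordant to $X\times S^2=M_k$.

Finally, $\pi_1(M_k)=\Z^2$ has trivial Whitehead group \cite{BHS}, and $\dim M_k\ge7$. By the $s$-cobordism theorem, $\partial\widetilde W$ is diffeomorphic to $M_k$. This proves Theorem~\ref{B}.\qed

\section{Reductions for Theorem \ref{A}}\label{reductions}

From now on, \emph{bounded} means bounded in terms of $d$ and $H_*(M;\Z)$, independently of any prime. The \emph{rank} of a finite group is the least $r$ such that every subgroup is $r$-generated. Besides the theorem of \cite{CPS}, we use the following results of \cite{CMPS} (Theorem 1.8, Theorem 1.3 and Section 2) on a finite $p$-group $P$ acting effectively on $M$.
\begin{enumerate}
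\item[(F1)] $P$ has bounded rank.
\item[(F2)] $P$ has a subgroup $H$ of bounded index such that the number of distinct stabilizers $H_x$, $x\in M$, is bounded.
\item[(F3)] If $M$ is connected and has no boundary, then $M^P$ has boundedly many components. Each is a cohomology manifold over $\F_p$, of dimension less than $\dim M$ if $P\ne1$.
\end{enumerate}

It suffices to find a subgroup of bounded index and of the required class, since we can then take its normal core. We may pass to the interior of $M$. The subgroup preserving all components has bounded index, and it embeds in the product of the groups induced on the components. So we may assume that $M$ is connected. We may also assume $d\ge2$, since otherwise the group is cyclic or dihedral.

Replace $M$ by the total space of its orientation line bundle. This is an oriented manifold of dimension $d+1$, homotopy equivalent to $M$. The action lifts canonically to it and preserves its orientation.

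The chain homotopy classes of self-maps of the singular chain complex of $M$ form a ring. Its additive group is finitely generated and determined by $H_*(M;\Z)$, and its units act faithfully on this additive group. By Minkowski's theorem, its finite groups of units have bounded order. So a subgroup of bounded index acts by maps chain homotopic to the identity.

By \cite{CPS}, we may assume that the group is nilpotent, hence the product of its Sylow subgroups. We can treat these separately, because a subgroup of bounded index in a $p$-group is proper for only boundedly many $p$.

For a Sylow subgroup, take $H$ as in (F2). It permutes the pairs consisting of a stabilizer $H_x$ and a component of $M^{H_x}$. There are boundedly many such pairs, so the kernel $P$ of this permutation action has bounded index. The components are locally compact, locally connected and metrizable, hence path connected.

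We have reached the following situation, which we assume from now on.
\begin{enumerate}
\item[(H1)] $M$ is connected, oriented and without boundary, of dimension $D=d+1\ge3$. The finite $p$-group $P$ acts effectively and preserves the orientation.
\item[(H2)] $P$ acts trivially on the homology and cohomology of $M$ with any constant coefficients. By Poincar\'e duality, it also acts trivially on $H_c^*(M;\Z)$.
\item[(H3)] For all $g\in P$ and $x\in M$, the element $g$ normalizes $P_x$, and $x$ and $gx$ are joined by a path in $M^{P_x}$.
\end{enumerate}
We must find a subgroup of $P$ of bounded index and class at most $1540D^6$.

\subsection*{Abelian subgroups}
Let $A\le P$ be abelian and let $Z$ be a trivial module. There is a Leray spectral sequence \cite[Chapter V]{Gr}
\begin{equation}\label{leray}
H^a(M/A;\mathcal H^b)\Longrightarrow H_A^{a+b}(M;Z),
\qquad \mathcal H^b_{Ax}=H^b(A_x;Z),
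\end{equation}
and there is one with compact supports. For $b>0$, the exponent of $A_x$ annihilates $H^b(A_x;Z)$. This follows from the split K\"unneth and universal coefficient sequences.

A closed invariant set $\Sigma\subseteq M$ is a countable union of compact sets on which the orbit map is injective, as one sees by stratifying by stabilizers. So $\dim\Sigma/A\le\dim\Sigma$. In particular, only $0\le a\le D$ occurs in \eqref{leray}.

The next lemma is a variant of the argument of \cite{Br}.

\begin{lem}\label{rank}
Every abelian subgroup of $P$ has rank at most $2D$.
\end{lem}

\begin{proof}
Let $E\le P$ be elementary abelian, and identify $H^D_c(M;\Z)$ with $\Z$. Consider the spectral sequence
\[
H^a(E;H^b_c(M;\Z))\Longrightarrow H^{a+b}_{E,c}(M;\Z).
\]
By (H2), the terms with $a>0$ are annihilated by $p$. At most $D$ differentials leave position $(0,D)$. So some $\xi\in H^D_{E,c}(M;\Z)$ restricts to $p^D$. By \eqref{leray} with compact supports, $p^D\xi$ comes from $H_c^D(M/E;\Z)$. Hence $p^{2D}$ lies in the image of
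\[
H_c^D(M/E;\Z)\to H_c^D(M;\Z).
\]

By Newman's theorem, the closed set $\Sigma$ of points with nontrivial stabilizer in $E$ is nowhere dense. Thus $\dim\Sigma/E<D$, and $H_c^D((M\setminus\Sigma)/E;\Z)$ surjects onto $H_c^D(M/E;\Z)$. Away from $\Sigma$, the orbit map is a covering of oriented manifolds of degree $|E|$. So the image above is $|E|\Z$, and $|E|$ divides $p^{2D}$.
\end{proof}

A group $(\Z/p^n)^s$ is called \emph{homocyclic}. Let $A$ be any finite abelian $p$-group, written additively, and write $A[m]$ for its $m$-torsion. Let $p^{n_1}<\dots<p^{n_l}$ be the distinct orders of its cyclic factors, and put $n_0=0$. Multiplication by $p^{n_{i-1}}$ gives an $\operatorname{Aut}(A)$-equivariant isomorphism
\begin{equation}\label{layers}
A[p^{n_i}]/A[p^{n_{i-1}}]\cong p^{n_{i-1}}\bigl(A[p^{n_i}]\bigr).
\end{equation}
The group on the right is a characteristic homocyclic subgroup of exponent $p^{n_i-n_{i-1}}$. We call these subgroups the \emph{layers} of $A$. Their number is at most the rank of $A$.

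Now let $A=\Z_p^s/p^n\Z_p^s$. Every automorphism of $A$ has a \emph{lift} to $\GL_s(\Z_p)$. If the automorphism has $p$-power order, each eigenvalue $\lambda$ of a lift satisfies $v(\lambda-1)>0$.

Suppose $n\ge2$, and put $V=\Hom(\Z_p^s,\Z_p)$. For every $\Z/p^{n-1}$-module $Z$ with trivial action there is a $\GL_s(\Z_p)$-equivariant isomorphism
\begin{equation}\label{coh}
H^*(A;Z)\cong\Lambda(V)\otimes S(V)\otimes Z,
\end{equation}
which is multiplicative when $Z$ is a commutative ring. The exterior generators come from $H^1(A;\Z/p^n)=V/p^nV$, and the polynomial generators come from $H^2(A;\Z)=V/p^nV$. The isomorphism follows from the cyclic case by the K\"unneth formula. We reduce modulo $p^{n-1}$ so that the degree one generators square to zero also when $p=2$.

\section{Point stabilizers}

Let $\St$ be the total Steenrod power, or the total Steenrod square if $p=2$. Let $U$ be the mod $p$ Thom class of the universal stable oriented topological bundle. Define the total class $\kappa$ by $\St^{-1}U=\kappa U$.

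\begin{lem}\label{lift}
There is a total class $\Theta\in\prod_iH^i(BSTOP;\Z_{(p)})$ whose reduction modulo $p$ is $\kappa$ if $p$ is odd, and $\kappa^2$ if $p=2$.
\end{lem}

\begin{proof}
For $p=2$, the class $\kappa$ is the inverse of the total Wu class. The Morgan--Sullivan class in $H^{4*}(BSTOP;\Z_{(2)})$ reduces to the square of the total Wu class, or to its inverse according to convention \cite{MS,TW}. Take this class or its inverse.

For odd $p$, the map $BSPL\to BSTOP$ is a $p$-local equivalence. Sullivan's orientation $MSPL\to KO[\frac12]$ (see \cite[Chapter 5]{MM} or \cite{Ba}) therefore gives, after complexification, a Thom class $MSTOP\to ku_{(p)}$ in connective $K$-theory. By Adams' integrality theorem for the Chern character \cite{Ad}, there is a class in $H^{2i(p-1)}(ku;\Z)$ which reduces modulo $p$ to a nonzero multiple of $\chi(P^i)\iota$. Here $\iota$ is the bottom class and $\chi(P^i)$ is the component of $\St^{-1}$ of degree $2i(p-1)$. Pull these classes back, rescale them by units of $\Z_{(p)}$, and apply the Thom isomorphism.
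\end{proof}

Let $\Theta_i$ be the component of $\Theta$ of degree $2i(p-1)$. Put
\[
h(y)=y-y^p+y^{p^2}-\cdots\in\F_p[[y]],\qquad\text{so that}\quad h+h^p=y.
\]
Define homogeneous polynomials $\theta_i\in\F_p[y_1,\dots,y_D]$ of degree $i(p-1)$ by
\[
\prod_{j=1}^D\frac{h(y_j)}{y_j}=1+\theta_1+\theta_2+\cdots.
\]

\begin{lem}\label{nozero}
There is an integer $N$, depending only on $D$, such that $\theta_1,\dots,\theta_N$ have no common zero in $\overline{\F}_p^{\,D}\setminus\{0\}$.
\end{lem}

\begin{proof}
If $p\ge D$, then $\theta_1,\dots,\theta_D$ are, up to sign, the elementary symmetric functions of the $y_j^{p-1}$. So $N=D$ works for these primes.

For each of the finitely many other primes, the Hilbert basis theorem reduces us to showing that the $\theta_i$, $i\ge1$, have no common nonzero zero. Suppose that they all vanish at a point whose nonzero coordinates are $a_1,\dots,a_m$. Then
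\[
\prod_{j=1}^m h(a_jT)=\prod_{j=1}^m a_jT .
\]
The series $h(a_jT)$ are algebraic over $\overline{\F}_p(T)$. Extend the valuation at $T=\infty$ to the field they generate. The equation $h(a_jT)+h(a_jT)^p=a_jT$ shows that each has a pole of order $1/p$. Hence $m/p=m$, and $m=0$.
\end{proof}

The bundle $M_P=EP\times_PM\to BP$ has an oriented vertical tangent microbundle. We also write $\Theta$ for the resulting class on $M_P$. If a subgroup $A\le P$ fixes $x$, there is an induced map $j_x\colon BA\to M_P$. Below, $\beta$ is the Bockstein.

\begin{lem}\label{local}
Let $E\le P_x$ be elementary abelian. There are nonzero classes $y_1,\dots,y_m$, with $m\le D$, which span $\beta H^1(E;\F_p)$ and satisfy
\[
j_x^*\Theta=\prod_{j=1}^m h(y_j)/y_j
\]
in each degree of $H^*(E;\F_p)$ modulo its nilradical.
\end{lem}

\begin{proof}
We follow the standard localization proof of Borel's formula, with coefficients in $\F_p$. The $H^*(E)$-module $H_E^*(M,M\setminus x)$ is free on the Thom class $U$ of the pulled back microbundle. Put $F=M^E$. By (F3), $H^*(F,F\setminus x)$ is spanned by a single class $w$, whose degree is the dimension of $F$ at $x$. In particular, $\St^{-1}w=w$.

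Restriction to $(F,F\setminus x)$ sends $U$ to $e\otimes w$ for some $e\in H^*(E)$. By the localization theorem \cite[\S3.1]{AP}, this restriction becomes an isomorphism when the nonzero elements of $\beta H^1(E)$ are inverted. So $e$ divides a product of such elements. Modulo the nilradical, $H^*(E)$ is a polynomial ring. In this ring $e$ is therefore a nonzero multiple of a product $\alpha_1\cdots\alpha_m$ of linear forms, with $m\le D$.

We have $\kappa e=\St^{-1}e$ and $\St^{-1}\alpha_j=h(\alpha_j)$. Hence $\kappa=\prod h(\alpha_j)/\alpha_j$. The formula follows, with $y_j=\alpha_j$ for odd $p$ and $y_j=\alpha_j^2$ for $p=2$.

Suppose that the $y_j$ do not span. Then they all vanish on a subgroup $C$ of order $p$, so $j_x^*\Theta$ restricts to $1$ on $C$, modulo nilpotents. But the formula for $C$ itself has at least one factor, since $\dim M^C<D$. By Lemma~\ref{nozero}, that product is not $1$. This is a contradiction.
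\end{proof}

Fix the following integer, which depends only on $D$:
\[
Q=\bigl(\max\{N,(4D)^{2D}\}\bigr)!\,.
\]

\begin{prop}\label{fixed}
Let $A\le P_x$ be homocyclic of exponent $p^n$, and let $g\in P$ normalize $A$. Every eigenvalue $\lambda$ of every lift $\gamma$ of conjugation by $g$ satisfies $v(\lambda^Q-1)\ge n-1$.
\end{prop}

\begin{proof}
We may assume $n\ge2$. Write $A=\Z_p^s/p^n\Z_p^s$, and let $c_g$ denote conjugation by $g$. The maps $j_{gx}\circ Bc_g$ and $j_x$ from $BA$ to $M_P$ are homotopic. By (H3), so are $j_{gx}$ and $j_x$. Thus each $j_x^*\Theta_i$ is invariant under $c_g$.

Reduce this class modulo $p^{n-1}$, and set the exterior generators in \eqref{coh} equal to zero. We obtain a $\gamma$-invariant homogeneous polynomial $f_i\in S(V)/p^{n-1}$ of degree $i(p-1)$.

Put $E=A[p]$. With coefficients in $\F_p$, restriction to $E$ kills the exterior generators and maps the polynomial generators to a basis of $\beta H^1(E;\F_p)$. By Lemmas \ref{local} and \ref{nozero}, the reductions of $f_1,\dots,f_N$ have no common zero in $\overline{\F}_p^{\,s}\setminus\{0\}$.

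Let $\cO$ be the ring of integers of $\Q_p(\lambda)$. Choose a $\lambda$-eigenvector $z\in\cO^s$ which is nonzero modulo the maximal ideal. For some $i\le N$, the value $f_i(z)$ is a unit of $\cO/p^{n-1}$. Since
\[
f_i(z)=f_i(\gamma z)=\lambda^{i(p-1)}f_i(z),
\]
we get $v(\lambda^{i(p-1)}-1)\ge n-1$. As $v(\lambda-1)>0$ and $p-1$ is a unit, this valuation equals $v(\lambda^i-1)$. Finally, $i$ divides $Q$.
\end{proof}

\section{The eigenvalue estimate}

We now remove the assumption that $A$ has a fixed point. Put $K=24D^3$.

\begin{prop}\label{main}
Let $A\le P$ be homocyclic of exponent $p^n$, and let $g\in P$ normalize $A$. Every eigenvalue $\lambda$ of every lift $\gamma$ of conjugation by $g$ satisfies
\[
n\le K\bigl(v(\lambda^Q-1)+1\bigr).
\]
\end{prop}

\begin{proof}
Put $\varpi=\lambda^Q-1$ and $\rho=v(\varpi)$. We may assume $\varpi\ne0$ and $n\ge2$.

\smallskip\noindent\emph{Step 1: reduction to conjugate eigenvalues.}
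Write $A=\Z_p^s/p^n\Z_p^s$. Choose an irreducible $\Q_p[\gamma]$-submodule of $\Q_p^s$ having $\lambda$ as an eigenvalue. Its intersection with $\Z_p^s$ is a direct summand of $\Z_p^s$. The image of this summand in $A$ is homocyclic of exponent $p^n$ and is normalized by $g$. Replace $A$ by this image.

The eigenvalues $\lambda_1,\dots,\lambda_s$ of $\gamma$ are now Galois conjugate, so $v(\lambda_j^Q-1)=\rho$ for all $j$. By Lemma~\ref{rank}, $s\le2D$. Let $\cO$ be the ring of integers of $\Q_p(\lambda_1,\dots,\lambda_s)$, and put $R=\cO/p^{n-1}$.

\smallskip\noindent\emph{Step 2: equivariant cohomology above the dimension.}
The polynomial $f(T)=\prod_j(T-\lambda_j^Q)$ lies in $\Z_p[T]$, and $f(\gamma^Q)=0$. By (H3), $g$ normalizes each $A_x=A\cap P_x$.

Consider a layer of $A_x$, of exponent $p^m$. Let $\eta$ be an eigenvalue of a lift of the action of $g$ on this layer. Since $f(g^Q)$ annihilates the layer, $v(f(\eta^Q))\ge m$. By Proposition~\ref{fixed}, $v(\eta^Q-1)\ge m-1$. Hence
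\[
m-1\le v(f(1))=s\rho.
\]
There are at most $s$ layers. So every $A_x$ is annihilated by $p^e$, where $e=\lfloor s(s\rho+1)\rfloor$. By \eqref{leray},
\begin{equation}\label{high}
p^{(D+1)e}\,H_A^i(M;R)=0\qquad(i>D).
\end{equation}

\smallskip\noindent\emph{Step 3: an extremal weight.}
For $\delta\in\Z^s$ write $\lambda^\delta=\prod\lambda_j^{\delta_j}$, and let $\epsilon_1,\dots,\epsilon_s$ be the standard basis. The subgroup
\[
\mathcal R=\{\delta\in\Z^s: v(\lambda^\delta-1)>\rho\}
\]
does not contain $Q\epsilon_1$. Its elements of $\ell^1$-norm at most $4D$ cannot span $\Q^s$. Otherwise they would generate a subgroup of $\Z^s$ of index at most $(4D)^{2D}$, and this index divides $Q$.

Choose a nonzero linear form $\ell$ on $\Q^s$ which vanishes on these elements. After scaling $\ell$ and renumbering, $\ell(\epsilon_1)=\max_j\ell(\epsilon_j)=2$. Put $J=\{j:\ell(\epsilon_j)>1\}$. Take the least $a\ge0$ such that $i_0=2a+|J|\ge D+2$. Then $i_0\le\max\{D+3,s\}\le2D$. Define
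\[
\omega=a\epsilon_1+\sum_{j\in J}\epsilon_j,\qquad\mu=\lambda^\omega.
\]

Let $W_i$ be the part of $\Lambda(V)\otimes S(V)\otimes\cO$ of cohomological degree $i$, and let $\tau$ be the operator on it induced by $\gamma$. Choose a basis $v_1,\dots,v_s$ of $V\otimes\cO$ with
\[
\tau v_j\in\lambda_jv_j+\langle v_1,\dots,v_{j-1}\rangle.
\]
Give $v_j$ \emph{weight} $\epsilon_j$ and \emph{height} $j-1$, in both the exterior and the symmetric factor, and extend additively to monomials. Then $\tau$ multiplies a monomial of weight $\alpha$ by $\lambda^\alpha$, modulo monomials of smaller height. The weight $\omega$ occurs in $W_{i_0}$, so $\mu$ is an eigenvalue of $\tau$ there.

Consider a monomial of degree $i<i_0$ and weight $\alpha$, whose exterior factors are indexed by $J'$. Each symmetric factor has degree $2$ and contributes at most $2$ to $\ell(\alpha)$. Hence
\[
\ell(\alpha)\le i+\sum_{j\in J'}(\ell(\epsilon_j)-1)
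< i_0+\sum_{j\in J}(\ell(\epsilon_j)-1)=\ell(\omega).
\]
The vector $\alpha-\omega$ has $\ell^1$-norm at most $4D$, so it is not in $\mathcal R$. That is, $v(\lambda^\alpha-\mu)\le\rho$.

So on $W_i$, for $i<i_0$, we can write $\tau-\mu=\Delta+\Delta'$, where $\Delta$ is diagonal, $\varpi\Delta^{-1}$ is integral, and $\Delta'$ is integral and lowers height. All heights are at most $i(s-1)<4D^2$. Therefore
\[
(\tau-\mu)^{-1}=\sum_{0\le j<4D^2}(-\Delta^{-1}\Delta')^j\Delta^{-1},
\]
and
\begin{equation}\label{resolvent}
\varpi^{4D^2}(\tau-\mu)^{-1}\in\operatorname{End}_{\cO}(W_i)\qquad(i<i_0).
\end{equation}

\smallskip\noindent\emph{Step 4: twisted cohomology.}
Let $\Gamma=A\rtimes_g\Z$ act on $M$ through its natural map to $P$. By \eqref{coh}, $H^i(A;Z)=W_i\otimes_{\cO}Z$ for every $R$-module $Z$, and one of the two generators of $\Z$ acts on this group by $\tau$. Let $Z(\mu)$ be the module $Z$ with $A$ acting trivially and this generator acting by $\mu^{-1}$. The Wang sequence reads
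\begin{multline*}
0\to\operatorname{coker}(\tau-\mu\mid W_{i-1}\otimes Z)\to H^i(\Gamma;Z(\mu))\\
\to\ker(\tau-\mu\mid W_i\otimes Z)\to0.
\end{multline*}
With \eqref{resolvent}, this gives
\begin{equation}\label{low}
\varpi^{8D^2}H^i(\Gamma;Z(\mu))=0\qquad(i<i_0)
\end{equation}
for every $R$-module $Z$.

On the other hand, $W_{i_0}$ contains a $\mu$-eigenvector which is nonzero modulo the maximal ideal. By the Wang sequence, its image in $W_{i_0}\otimes R$ lifts to a class $\xi\in H^{i_0}(\Gamma;R(\mu))$. The annihilator of $\xi$ in $R$ is zero.

\smallskip\noindent\emph{Step 5: comparing exponents.}
The Wang sequence for $M$ shows that $H^{i_0}_\Gamma(M;R(\mu))$ is an extension of subquotients of $H_A^{i_0}(M;R)$ and $H_A^{i_0-1}(M;R)$. Since $i_0-1>D$, equation \eqref{high} shows that $p^{2(D+1)e}\xi$ lies in the kernel of the edge map
\[
H^{i_0}(\Gamma;R(\mu))\to H^{i_0}_\Gamma(M;R(\mu)).
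\]

By (H2), the Serre spectral sequence of $M_\Gamma\to B\Gamma$ has
\[
E_2^{i,j}=H^i\bigl(\Gamma;H^j(M;R)(\mu)\bigr).
\]
The kernel of the edge map is filtered by the images of the differentials from positions $(i_0-j-1,j)$, $1\le j\le D$. By \eqref{low}, it is annihilated by $\varpi^{8D^3}$. So $\varpi^{8D^3}p^{2(D+1)e}$ annihilates $\xi$, and hence is zero in $R$. Thus
\[
n-1\le8D^3\rho+2(D+1)s(s\rho+1)\le24D^3\rho+8D^2.
\]
This implies $n\le K(\rho+1)$.
\end{proof}

\section{From eigenvalues to nilpotency class}

We use two classical results on matrices.

\emph{Amitsur's formula} \cite{Am}. Over a commutative ring, the coefficients of the characteristic polynomial of $\sum a_iX_i$ are universal integer polynomials in the scalars $a_i$ and in the coefficients of the characteristic polynomials of products of the matrices $X_i$.

\emph{Shirshov's theorem} \cite[\S4.2]{Ro}. Suppose that a finitely generated algebra over a commutative ring $C$ satisfies a monic multilinear identity of degree $m$. If all words of length at most $m$ in the generators are integral over $C$, then the algebra is a finitely generated $C$-module. For algebras of $s\times s$ matrices we may take $m=2s$, by the Amitsur--Levitzki theorem.

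\begin{lem}\label{matrix}
Let $H\le\GL_s(\Z/p^n)$, and let $\nu$ be an integer with $1\le\nu\le n$. Suppose that every element of $H$ has characteristic polynomial $(T-1)^s$ modulo $p^\nu$. If $m\ge2s^2n/\nu+s$, then
\[
(g_1-1)\cdots(g_m-1)=0\qquad\text{for all }g_1,\dots,g_m\in H.
\]
\end{lem}

\begin{proof}
For each $g\in H$ choose a matrix $X_g$ over $\Z_p$ lifting $g-1$. Modulo $p^\nu$, a nonempty word in the $X_g$ has the form $\sum a_gg$ with $\sum a_g=0$. By Amitsur's formula, its characteristic polynomial modulo $p^\nu$ does not change if every $g$ is replaced by the identity matrix. So that polynomial is $T^s$ modulo $p^\nu$, and all eigenvalues of the word have valuation at least $\nu/s$.

Take a finite extension of $\Q_p$ whose ring of integers $\cO$ contains an element $z$ with $v(z)=\nu/(2s^2)$. Every word of length at most $2s$ in the matrices $z^{-1}X_g$ has integral eigenvalues. By Shirshov's theorem, the unital $\cO$-algebra which these matrices generate is a finitely generated $\cO$-module. Applying this algebra to $\cO^s$, we get a lattice $\mathcal L$ with $X_g\mathcal L\subseteq z\mathcal L$ for all $g$.

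Choose a basis $b_1,\dots,b_s$ of $\cO^s$ and nonzero scalars $c_i$ such that the $c_ib_i$ form a basis of $\mathcal L$. In the basis $b_i$, the entries $x_{ij}$ of every $X_g$ satisfy
\[
v(x_{ij})\ge0,\qquad v(x_{ij})\ge v(z)+v(c_i)-v(c_j).
\]

An entry of a product of $m$ of the $X_g$ is a sum of terms indexed by walks of length $m$ in $\{1,\dots,s\}$. Each walk splits into cycles and a path of length less than $s$. By the second inequality, a cycle of length $l$ contributes valuation at least $l\,v(z)$. By the first, the path contributes at least $0$. So every entry has valuation at least $(m-s)v(z)\ge n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We first find a normal subgroup $P_0$ of bounded index in $P$, each of whose elements is a $Q$-th power in $P$. If $p\nmid Q$, take $P_0=P$.

Otherwise $p$ is bounded. By (F1), so is the rank $r$ of $P$. By \cite[Theorem 2.13]{DDMS}, $P$ has a powerful characteristic subgroup $P_1$ of index bounded in terms of $p$ and $r$. Let $p^a$ be the $p$-part of $Q$. By \cite[Theorem 2.7]{DDMS}, the $p^a$-th powers in $P_1$ form a characteristic subgroup, whose index in $P_1$ is at most $p^{ar}$. Take this subgroup as $P_0$.

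Next let $A\cong(\Z/p^n)^s$ be a homocyclic normal subgroup of $P$, and put
\[
\nu=\max\{1,\lceil n/K\rceil-1\}.
\]
Then $n/(2K)\le\nu\le n$. Write a given element of $P_0$ as $g^Q$ with $g\in P$, and let $\gamma$ lift the action of $g$ on $A$. By Proposition~\ref{main}, each eigenvalue of $\gamma^Q-1$ has valuation at least $n/K-1$. This valuation is also positive. The characteristic polynomial of $\gamma^Q$ has coefficients in $\Z_p$, so it is $(T-1)^s$ modulo $p^\nu$.

Thus Lemma~\ref{matrix} applies to the action of $P_0$ on $A$. Since $s\le2D$,
\[
2s^2n/\nu+s\le4Ks^2+s\le385D^5.
\]
Writing $[A,{}_mP_0]$ for the $m$-fold iterated commutator, we get $[A,{}_{385D^5}P_0]=1$.

Now let $A$ be any abelian normal subgroup of $P$. It has at most $2D$ layers, and each is a homocyclic normal subgroup of $P$. By \eqref{layers},
\[
[A,{}_{770D^6}P_0]=1.
\]

Finally, let $c$ be the class of $P_0$, and put $j=\lfloor c/2\rfloor+1$. The term $\gamma_j(P_0)$ of the lower central series is normal in $P$. It is abelian, because $2j>c$. Taking it as $A$ gives $\gamma_{j+770D^6}(P_0)=1$. Hence $c\le c/2+770D^6$, that is, $c\le1540D^6$. By Section~\ref{reductions}, this proves the theorem.
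\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Let $\mathcal G\le\Homeo(M)$ be locally finite. For each finite subgroup $G\le\mathcal G$, consider the set of normal subgroups of $G$ satisfying the two bounds of Theorem~\ref{A}. These sets are finite and nonempty, and they form an inverse system under intersection with smaller finite subgroups. So there is a compatible choice $(N_G)$. The union of the $N_G$ is a normal subgroup of $\mathcal G$ satisfying the same bounds on index and class.
\end{proof}

\end{document}
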